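\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cmax}{C_{\max}}
\newcommand{\IIC}{\mathbf{E}_{\mathrm{IIC}}}

\title{Critical Window and IIC on Transitive Expanders\\ and Finite Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
One way to define the Incipient Infinite Cluster (IIC) is to look at the largest critical cluster of a large finite graph from one of its vertices, chosen uniformly. We carry this out for bond percolation on all transitive expanders of bounded degree, and on all bounded-degree Cayley graphs of non-abelian finite simple groups. We prove that these graphs satisfy the triangle condition and have the critical window of the Erd\H{o}s--R\'enyi graph. On $n$ vertices, the window has width $n^{-1/3}$, the largest cluster inside it has size of order $n^{2/3}$, and this cluster converges locally to the IIC of the limit graph. Neither the girth nor the degree is assumed to be large. The key step is a Markov property at the bridges of a cluster, which replaces the one at open circuits used in the plane. It yields a convolution inequality for the two-point function that holds on every graph.
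\end{abstract}

\section{Introduction}

Bernoulli bond percolation keeps each edge of a graph independently with probability $p$. The kept edges are called open, and the components they form are the clusters. On an infinite transitive graph with critical parameter $p_c<1$, all clusters at $p_c$ are finite \cite{oaiA}, although their expected size is infinite. The Incipient Infinite Cluster (IIC) describes what a very large one looks like from the inside. Kesten \cite{ke86} constructed it in the plane by conditioning the origin on being connected far away, and Hillairet \cite{hil25} recently gave a short quantitative proof of this convergence. That proof rests on a Markov property at open circuits, which, as pointed out in \cite{hil25}, is not available outside the plane.

Another definition of the IIC, which goes back to Borgs, Chayes, Kesten and Spencer \cite{bcks01} and J\'arai \cite{jar03}, involves no conditioning. One takes the largest cluster of a large finite graph at criticality, and roots it at a uniform vertex. This raises a prior question: where is the critical regime of the finite graph, and how large are its clusters there? In this article, we give a substitute for the circuit Markov property which holds on every graph. We use it to determine both the critical window and the IIC for a wide class of finite transitive graphs.

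\subsection{Previously known critical windows}

Let $G$ be a finite connected transitive graph with $n$ vertices, and let $o$ be one of them. We write $C_x$ for the cluster of $x$, $\Cmax$ for a largest cluster, and $\tau(x,y)=\PP_p(x\lr y)$. The \textbf{susceptibility} and the \textbf{triangle diagram} are
\[
\chi(p)=\sum_x\tau(o,x),\qquad \nabla(p)=\sum_{x,y}\tau(o,x)\tau(x,y)\tau(y,o).
\]
Following Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{bchss}, we define the critical point $p_*$ of $G$ by $\chi(p_*)=n^{1/3}$.

On the complete graph, $|\Cmax|$ is of order $n^{2/3}$ when $p/p_*=1+O(n^{-1/3})$. It is much smaller below this window and much larger above it. The same is expected on all high-dimensional transitive graphs. The behaviour inside and below the window is derived in \cite{bchss} from a smallness assumption on the triangle diagram. This assumption is checked there, by the lace expansion, for the hypercube and for high-dimensional tori. Van der Hofstad and Nachmias \cite{hn17} obtained the whole picture under random walk conditions which cover the hypercube and some expanders of large degree and large girth. For expanders of fixed degree, the reference result is the following.

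\begin{theorem}[\cite{nac09}, Large-girth window]
Let $d\ge3$ and $\eps>0$. On $d$-regular transitive expanders with girth at least $(\frac23+\eps)\log_{d-1}n$, the largest cluster at $p=\frac{1+O(n^{-1/3})}{d-1}$ has size of order $n^{2/3}$.
\end{theorem}

All these results compare the graph with a tree, and thus need a small parameter. For general transitive expanders, the threshold for a giant cluster is known to converge to the critical parameter of the local limit \cite{bnp11}. To our knowledge, the following question has remained open.

\begin{question}\label{q1}
Does every sequence of transitive expanders of bounded degree have the critical window of the complete graph?
\end{question}

The closest non-perturbative result concerns infinite graphs. It is the recent proof \cite{oaiB} that the critical two-point matrix is bounded on $\ell^2$, and that $p_c<p_u$, on non-amenable quasi-transitive graphs. We do not use it.

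\subsection{Main result}

We answer Question \ref{q1} positively, for a class which also contains graphs that are far from being expanders. Call a family of finite connected transitive graphs \textbf{admissible} if the degrees are bounded by some $\Delta$ and one of the following holds.
\begin{enumerate}
\item[(a)] There is $h>0$ such that, in each graph, every set $S$ of at most $n/2$ vertices has at least $h|S|$ boundary edges.
\item[(b)] There is a function $f$ such that each graph has a transitive group of automorphisms $\Gamma$ in which every subgroup $L$ of index at most $k$ satisfies $|L/[L,L]|\le f(k)$, for all $k$.
\end{enumerate}
Cayley graphs of non-abelian finite simple groups satisfy (b) with $f(k)=k!$, whatever the generators. Symmetric groups satisfy (b) as well. Some assumption is necessary, as cycles show.

A \textbf{local function} of radius $k$ is a function $\phi$ of finite rooted graphs, up to isomorphism, with values in $[-1,1]$. We write $\phi_x$ for its value on the ball of radius $k$ around $x$ in the graph $C_x$. On an infinite transitive graph with $p_c<1$, we define the IIC as van der Hofstad and J\'arai \cite{hj04} do in high dimensions, by
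\begin{equation}\label{iic}
\IIC[\phi]=\lim_{p\uparrow p_c}\frac1{\chi(p)}\sum_x\EE_p[\phi_o\,;\,o\lr x].
\end{equation}
The existence of this limit will be checked along the way.

\begin{theorem}[Critical window and IIC]\label{main}
Consider a sequence of graphs in an admissible family with $n\to\infty$. Let $p=p_*+\lambda n^{-1/3}$, where $\lambda$ may vary along the sequence.
\begin{enumerate}
\item[(i)] If $\lambda\to-\infty$, then $|\Cmax|/n^{2/3}\to0$ in probability.
\item[(ii)] If $\lambda$ is bounded, then $|\Cmax|/n^{2/3}$ and its inverse are tight.
\item[(iii)] If $\lambda\to+\infty$, then $|\Cmax|/n^{2/3}\to\infty$ in probability.
\item[(iv)] If $\lambda$ is bounded and the graphs converge locally to $G_\infty$, then $p\to p_c(G_\infty)<1$, and for every local function $\phi$,
\[
\frac1{|\Cmax|}\sum_{x\in\Cmax}\phi_x\longrightarrow\IIC[\phi]\quad\text{in probability},
\]
where the IIC is that of $G_\infty$.
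\end{enumerate}
\end{theorem}

The main step is the following bound.

\begin{theorem}[Triangle condition]\label{triangle}
For every admissible family and every $A>0$, there is $C$ such that $\nabla(p)\le C$ on every graph of the family, for all $p$ with $\chi(p)\le An^{1/3}$.
\end{theorem}

\subsection{An inequality for general graphs}

Both theorems come from an inequality which requires no symmetry. We write $\tau(x,y,z)$ for the probability that $x,y,z$ belong to one cluster.

\begin{theorem}[Convolution inequality]\label{conv}
Consider bond percolation on a finite graph with arbitrary edge probabilities. For all vertices $a,b$ and every non-negative function $\nu$ on the vertices, the quantity
\begin{align*}
\cE(a,b)={}&\tau(a,b)-2\sum_s\nu(s)\tau(a,s)\tau(s,b)\\
&+\sum_{s,t}\nu(s)\nu(t)\big[2\tau(a,t)\tau(t,s)\tau(s,b)+3\tau(a,s,t)\tau(s,t,b)\big]
\end{align*}
is non-negative.
\end{theorem}

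Bounding the last term by Gladkov's inequality \eqref{gladkov} and optimising over multiples of $\nu$, we obtain
\[
\Big(\sum_s\nu(s)\tau(a,s)\tau(s,b)\Big)^2\le26\,\tau(a,b)\sum_{s,t}\nu(s)\nu(t)\tau(a,t)\tau(t,s)\tau(s,b).
\]
With $2$ in place of $26$, this is the second moment inequality for the occupation measure of a Markov chain with Green function $\tau$. For the Ising model, bounds of this kind follow from the switching lemma (see \cite{adc21}), and they served as our model. Percolation has no switching lemma.

\subsection{Proof overview}

We explore the cluster of $a$ and give a weight to each of its bridges. Under these weights, the part of the cluster beyond the bridge is distributed exactly as an independent cluster. This follows from the martingale identity behind the decision-tree version of the Harris inequality \cite{gla24}. The total weight $W$ of the bridges between $a$ and $b$ plays the role of an occupation time, and Theorem \ref{conv} is the inequality $\EE[(\one_{a\lr b}-W)^2]\ge0$.

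By spreading $\nu$ over many well-separated scales, we can make $W$ almost equal to $1$ on a typical long connection. This has two consequences. First, the neighbourhood of $b$ is almost independent of that of $a$, which gives the IIC. Second, large level sets of $\tau(o,\cdot)$ barely move when $o$ is replaced by a neighbour.

If the triangle diagram were large, there would be such a level set of size $o(n)$. This is impossible in an expander. In case (b), Theorem \ref{conv} also shows that the level set behaves like an approximate group, and the theorem of Breuillard, Green and Tao \cite{bgt12} then produces a large nilpotent quotient.

\subsection{Perspectives}

Our proofs use compactness, so they give neither explicit constants nor a speed of convergence in (iv). In particular, they do not settle the question of \cite{hil25} whether convergence to the IIC on $\mathbb Z^d$, $d\ge3$, is polynomially fast. We also determine only the order of magnitude of $|\Cmax|$.

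\begin{question}
On admissible families, do the rescaled cluster sizes in the window converge to Aldous's limit \cite{ald97} for the complete graph?
\end{question}

\section{Proofs}

\subsection{Setting}

We write $\Lambda_r(x)$ for the ball of radius $r$ around $x$ in the ambient graph, and $\tau_s=\tau(o,s)$. Transitive graphs are connected and locally finite. We freely use the Harris inequality, Russo's formula, and the tree-graph bound $\tau(x,y,z)\le\sum_w\tau(x,w)\tau(w,y)\tau(w,z)$ of \cite{an84}.

For a symmetric, automorphism-invariant kernel $f\ge0$ on a transitive graph, let $\|f\|=(\sum_xf(o,x)^{3/2})^{2/3}$. H\"older's inequality applied to $(fg)^{1/2}(gh)^{1/2}(hf)^{1/2}$ gives
\begin{equation}\label{young}
\sum_{x,y}f(o,x)g(x,y)h(y,o)\le\|f\|\,\|g\|\,\|h\|,\qquad\text{so that}\quad\nabla\le\|\tau\|^3.
\end{equation}
We rely on the following known results.

\begin{enumerate}
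\item[(E1)] \cite[Theorem 1.1]{gla24} For bond percolation on any graph,
\begin{equation}\label{gladkov}
\tau(x,y,z)^2\le8\,\tau(x,y)\tau(y,z)\tau(x,z).
\end{equation}

\item[(E2)] \cite{oaiA} An infinite transitive graph with $p_c<1$ has no infinite cluster at $p_c$. In case (a), we only need this for graphs of exponential growth, where it is due to Hutchcroft \cite{hut16}.

\item[(E3)] Let $G_\infty$ be infinite and transitive. Then $\chi(p_c)=\infty$ \cite{an84}. For $p<p_c$, the finite-size criterion of \cite{dt16} gives $r$ and $C$ such that $\chi(p)\le C$ on every transitive graph with the same ball of radius $r$ as $G_\infty$. If $p_c=1$, then $|\Lambda_r|=O(r)$ \cite{dgrsy}.

\item[(E4)] \cite{an84}, \cite[Sections 1.1 and 1.2]{hut22} Let $q<1$. On finite transitive graphs of degree at most $\Delta$, with constants depending on $\Delta$ and $q$,
\begin{equation}\label{diff}
c\,\frac{\chi(\chi-\nabla)}{\nabla^2}\le\chi'\le C\chi^2\qquad\text{on }(0,q],
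\end{equation}
and for $0<p_1\le p_2\le q$ and $m\ge1$,
\begin{equation}\label{entropy}
\PP_{p_2}(|C_o|\ge m)\le C\Big(\frac1m+\frac{(p_2-p_1)^2}{p_1}\Big)\chi(p_1).
\end{equation}

\item[(E5)] \cite[Theorem 2.2]{hut21} On a finite graph, let $M$ be the least integer with $\PP(|\Cmax|\ge M)\le e^{-1}$. For $\alpha\ge1$,
\[
\PP(|\Cmax|<M/\alpha)\le27/\alpha,\qquad\PP(|C_o|\ge\alpha M)\le e^{1-\alpha/9}\,\PP(|C_o|\ge M).
\]

\item[(E6)] \cite[Theorem 5.4]{tao08} combined with \cite[Theorem 1.6]{bgt12}. For every $c>0$ there is $C$ with the following property. Let $X$ be a finite subset of a group, with at least $c|X|^3$ solutions to $x_1x_2=x_3x_4$ in $X$. Then there are subgroups $H\lhd L$ such that $|H|\le C|X|$, the group $L/H$ is nilpotent of step at most $C$, and some left coset of $L$ contains at least $|X|/C$ elements of $X$.
\end{enumerate}

\subsection{Markov property at bridges}

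In this subsection and the next, $G$ is any finite graph, with edge probabilities $p_e\in[0,1]$. Fix a vertex $a$ and an ordering of the edges. We explore $C_a$ depth-first. Initially, only $a$ is reached. At each step, we take the most recently reached vertex having an unexamined edge to an unreached vertex, and we examine the first such edge. If it is open, its other endpoint becomes reached. We stop when no such edge is left.

Let $e_j$ be the edge examined at step $j$, and $v_j$ its unreached endpoint. Let $A_j$ and $\cF_j$ be the reached set and the available information after step $j$. Put $\sigma_j=p_{e_j}(1-p_{e_j})$. Sums over $j$ run over all steps.

If $e_j$ is open and its removal separates $v_j$ from $a$, let $K_j$ be the open subgraph which it cuts off from $a$. Otherwise let $K_j=\emptyset$. Every bridge of $C_a$ arises in this way. For a non-empty set $X$ of vertices, let $g_j(X)$ be the probability, given $\cF_{j-1}$, that after deleting $e_j$ the cluster of $v_j$ contains $X$ but not $a$. Thus
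\[
\PP(X\subseteq K_j\mid\cF_{j-1})=p_{e_j}g_j(X).
\]
A cluster avoiding $a$ uses no examined edge, so $g_j(s)\le\tau(v_j,s)$ and $g_j(s,t,b)\le\tau(s,t,b)$. We define the weights
\[
w_j(s)=(1-p_{e_j})\,g_j(s)\,\one\{s\in K_j\}.
\]

For an adapted process $U$, let $U_j^1$ and $U_j^0$ be the values of $U_j$ when $e_j$ is open and closed respectively. Then
\begin{equation}\label{cov}
\operatorname{Cov}(U_j,Z_j\mid\cF_{j-1})=\sigma_j(U_j^1-U_j^0)(Z_j^1-Z_j^0).
\end{equation}
The martingale $Y_j(s)=\PP(a\lr s\mid\cF_j)$ satisfies $Y^1_j(s)-Y^0_j(s)=g_j(s)$. Therefore
\begin{equation}\label{YY}
\EE\sum_j\sigma_jg_j(s)g_j(t)=\tau(a,s,t)-\tau(a,s)\tau(a,t).
\end{equation}

\begin{lemma}\label{fresh}
For every vertex $s$ and every real function $\psi$ of subgraphs of $G$,
\[
\EE\sum_jw_j(s)\psi(K_j)=\tau(a,s)\,\EE[\psi(C_s)\,;\,a\notin C_s].
\]
\end{lemma}

\begin{proof}
Let $Z_j=\EE[\psi(C_s)\one\{a\notin C_s\}\mid\cF_j]$. Opening $e_j$ attaches the cluster of $v_j$ to that of $a$ and changes no other cluster. Hence
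\[
p_{e_j}(Z_j^0-Z_j^1)=\EE[\psi(K_j)\one\{s\in K_j\}\mid\cF_{j-1}].
\]
By \eqref{cov}, $\EE[w_j(s)\psi(K_j)\mid\cF_{j-1}]=-\operatorname{Cov}(Y_j(s),Z_j\mid\cF_{j-1})$. At the end of the exploration $C_a$ is known, so $Y(s)Z=0$. Summing over $j$, the left-hand side of the lemma equals $Y_0(s)Z_0$.
\end{proof}

\subsection{Second moment and proof of Theorem \ref{conv}}

Fix a vertex $b$, and let $W_s=\sum_jw_j(s)\one\{b\in K_j\}$.

\begin{lemma}\label{second}
For all vertices $s,t$,
\[
\EE[W_sW_t]\le\tau(a,t)\tau(t,s)\tau(s,b)+\tau(a,s)\tau(s,t)\tau(t,b)+3\tau(a,s,t)\tau(s,t,b).
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We first show that
\begin{equation}\label{step1}
\EE[W_s\,;\,t\in C_a]\le\tau(a,s)\tau(s,t,b)+\tau(a,s,t)\tau(s,b).
\end{equation}
By Lemma \ref{fresh}, the terms of $W_s$ with $t\in K_j$ contribute at most $\tau(a,s)\tau(s,t,b)$. For the other terms, conditioning on the cluster of $v_j$ with $e_j$ deleted gives
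\[
\PP(s,b\in K_j,\ t\in C_a\setminus K_j\mid\cF_{j-1})\le p_{e_j}g_j(s,b)Y_j^0(t).
\]
Let $U_j=Y_j(s)Y_j(t)$, so that $g_j(s)Y_j^0(t)\le U_j^1-U_j^0$. The other terms therefore contribute at most
\[
S=\EE\sum_j\sigma_j(U_j^1-U_j^0)\,g_j(s,b).
\]
The martingale $Z_j=\PP(s\lr b,\ a\notin C_s\mid\cF_j)$ is bounded by $\tau(s,b)$ and satisfies $Z_j^1-Z_j^0=-g_j(s,b)$. Applying \eqref{cov} twice,
\[
\EE[U_jZ_j\mid\cF_{j-1}]=\big(U_{j-1}+\sigma_jg_j(s)g_j(t)\big)Z_{j-1}-\sigma_j(U_j^1-U_j^0)g_j(s,b).
\]
Since $UZ=0$ at the end, summing over $j$ and using \eqref{YY} gives
\[
S=U_0Z_0+\EE\sum_j\sigma_jg_j(s)g_j(t)Z_{j-1}\le\tau(a,s,t)\tau(s,b).
\]
This proves \eqref{step1}.

\emph{Step 2.} Fix $j$ and condition on $\cF_{j-1}$. Let $D$ be the vertex set of the cluster of $a$ after deleting $e_j$. Then $K_j\ne\emptyset$ exactly when $e_j$ is open and $v_j\notin D$, and in this case $K_j$ is the cluster of $v_j$ in $G\setminus D$. Let $W_s^{>j}$ be the part of $W_s$ coming from the bridges inside $K_j$. Let $W_s^D$ be the variable $W_s$ constructed in $G\setminus D$ from the source $v_j$, with the same ordering of edges. We claim that, when $K_j\neq\emptyset$,
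\begin{equation}\label{step2}
W_s^{>j}\le\EE[W_s^D\mid\cF_{j-1},K_j].
\end{equation}

After step $j$, the depth-first exploration reaches all of $K_j$ before it examines any edge that does not touch $K_j$. It examines the edges of $G\setminus D$ in the same order as the exploration of $G\setminus D$ from $v_j$. Thus $W_s^{>j}$ is determined by $\cF_{j-1}$ and $K_j$, and both $W_s^{>j}$ and $W_s^D$ are sums over the same bridges. Let $e_m$ be one of these, and let $g^D(s)$ be the analogue of $g_m(s)$ for this edge in $G\setminus D$. It suffices to show that $g_m(s)\le\EE[g^D(s)\mid\cF_{j-1},K_j]$.

Let $\omega'$ be an independent sample of the edges that are unexamined before step $m$, with $e_m$ deleted. Then $g_m(s)$ is the probability that the $\omega'$-cluster of $v_m$ contains $s$ and avoids $A_{m-1}$. Let $D'$ consist of $A_{j-1}$ and of the vertices joined to it by $\omega'$-open edges not touching $K_j$. No edge disjoint from $K_j$ is examined between steps $j$ and $m$, so $D'$ has the conditional law of $D$ given $\cF_{j-1}$ and $K_j$.

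If the $\omega'$-cluster of $v_m$ avoids $A_{m-1}$, then it avoids $D'$, so it is also the cluster of $v_m$ in $G\setminus D'$. Given $D'$, the unexamined edges of $G\setminus D'$ have their original law under $\omega'$. Hence $g_m(s)\le\EE[g^{D'}(s)]$, which proves \eqref{step2}.

\emph{Step 3.} Given $\cF_{j-1}$ and $D\not\ni v_j$, the edge $e_j$ and the edges of $G\setminus D$ are independent, with their original laws. Let $\tau_D$ denote connection probabilities in $G\setminus D$, set to $0$ when an argument lies in $D$. Given $\cF_{j-1}$, the means of $\tau_D(v_j,s)$ and $\tau_D(v_j,s,t)$ are $g_j(s)$ and $g_j(s,t)$. Use \eqref{step2}, and then \eqref{step1} in $G\setminus D$ together with $\tau_D\le\tau$. This gives
\[
\EE[w_j(t)W_s^{>j}\mid\cF_{j-1}]\le\sigma_jg_j(t)\big[g_j(s)\tau(s,t,b)+g_j(s,t)\tau(s,b)\big].
\]
Lemma \ref{fresh} shows that $\EE\sum_j\sigma_jg_j(t)g_j(s,t)\le\tau(a,t)\tau(t,s)$. Together with \eqref{YY}, this yields
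\[
\EE\sum_jw_j(t)W_s^{>j}\le\tau(a,s,t)\tau(s,t,b)+\tau(a,t)\tau(t,s)\tau(s,b).
\]
The sets $K_j$ which contain $b$ are nested. So $\EE[W_sW_t]$ is the sum of the last expression, of the same one with $s$ and $t$ exchanged, and of a diagonal term. The diagonal term is at most $\EE\sum_j\sigma_jg_j(s)g_j(t)g_j(s,t,b)\le\tau(a,s,t)\tau(s,t,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
Attach a new vertex $a'$ to $a$ by an edge of probability $\delta$, and explore from $a'$. This multiplies by $\delta$ all connection probabilities involving the source. The variable $W=\sum_s\nu(s)W_s$ vanishes unless $a'\lr b$. By Lemma \ref{fresh},
\[
\EE[W]=\delta\sum_s\nu(s)\tau(a,s)\big(\tau(s,b)-\delta\tau(a,s,b)\big).
\]
With Lemma \ref{second}, we get
\begin{equation}\label{L2}
0\le\EE[(\one_{a'\lr b}-W)^2]\le\delta\,\cE(a,b)+O(\delta^2).
\end{equation}
Divide by $\delta$ and let $\delta\to0$.
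\end{proof}

The same argument controls the local picture around $b$.

\begin{lemma}\label{localpic}
Let $\phi$ be a local function of radius $k$, and suppose $a\notin\Lambda_k(b)$. Then
\begin{multline*}
\Big|\EE[\phi_b\,;\,a\lr b]-\sum_s\nu(s)\tau(a,s)\EE[\phi_b\,;\,s\lr b]\Big|\\
\le\sqrt{\tau(a,b)\cE(a,b)}+2\sum_{v\in\Lambda_k(b)}\sum_{u\sim v}\tau(a,u)\sum_s\nu(s)\tau(v,s)^2.
\end{multline*}
\end{lemma}

\begin{proof}
Keep the vertex $a'$. By \eqref{L2} and Cauchy--Schwarz, replacing $\one_{a'\lr b}$ by $W$ in $\EE[\phi_b\one_{a'\lr b}]$ costs at most $\delta\sqrt{\tau(a,b)\cE(a,b)}+o(\delta)$. In the term of $W$ indexed by $j$, we now evaluate $\phi_b$ in $K_j$ instead of $C_b$. This changes nothing unless $v_j\in\Lambda_k(b)$. The expected value of the weight $w_j(s)$ carried by a given oriented edge $(u,v)$ is at most $\delta\tau(a,u)\tau(v,s)^2$, which accounts for the second error term. Apply Lemma \ref{fresh}, divide by $\delta$ and let $\delta\to0$.
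\end{proof}

Theorem \ref{conv} and Lemma \ref{localpic} extend to infinite locally finite graphs by exhaustion, provided $\nu$ has finite support.

\subsection{Almost optimal weights}

On a transitive graph, for finitely supported $\mu,\nu\ge0$, set
\[
\cL(\nu)=\sum_s\nu(s)\tau_s,\qquad
\cQ(\mu,\nu)=\sum_{s,t}\mu(s)\nu(t)\tau(s,t)\big(\tau_s+\tau_t+24\sqrt{\tau_s\tau_t}\big).
\]
Suppose $\chi<\infty$. By \eqref{gladkov} and Cauchy--Schwarz, $\sum_a\tau(a,s,t)\le\chi\sqrt{8\tau(s,t)}$. Bounding $\tau(s,t,o)$ by \eqref{gladkov} too, we obtain
\begin{equation}\label{cap}
0\le\frac1\chi\sum_a\cE(a,o)\le1-2\cL(\nu)+\cQ(\nu,\nu).
\end{equation}

Say that $\nu$ is \textbf{normalised} if $\sum_t\nu(t)\tau(s,t)\le1$ for all $s$, with equality at $s=o$. In this case $\cL(\nu)=1$, and since $2\sqrt{\tau_s\tau_t}\le\tau_s+\tau_t$,
\begin{equation}\label{26}
\cQ(\nu,\nu)\le26\sum_{s,t}\nu(s)\nu(t)\tau_s\tau(s,t)\le26.
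\end{equation}

A \textbf{critical sequence} is a sequence of transitive graphs and of parameters $p$, with $\chi<\infty$, such that the graphs converge locally to an infinite graph $G_\infty$ and $p\to p_c(G_\infty)<1$. We omit the index, and we identify each fixed ball of $G_\infty$ with the corresponding ball of the graphs far enough in the sequence. The probability that $o$ is connected to distance $r$ converges to its critical value on $G_\infty$, which tends to $0$ with $r$ by (E2). Hence connection probabilities between fixed vertices converge, also jointly with local events, and
\begin{equation}\label{decay}
\lim_{r\to\infty}\ \limsup\ \sup_{t\notin\Lambda_r(s)}\tau(s,t)=0.
\end{equation}
Moreover $\chi\to\infty$, by (E3).

Fix a finitely supported $\mu\ge0$, and let $\nu$ be normalised with $\sup\nu\to0$. We claim that
\begin{equation}\label{orth}
\cQ(\mu,\nu)=\sum_s\mu(s)\tau_s\sum_t\nu(t)\tau(s,t)+o(1),
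\end{equation}
both along a critical sequence and on $G_\infty$ at $p_c$. The displayed sum is the first of the three terms of $\cQ$, and is at most $\cL(\mu)$. The second term is the mean of $\sum_s\mu(s)\tau(s,t)$ under the probability measure $\nu(t)\tau_t$. This measure gives vanishing mass to every fixed ball, so the second term tends to $0$ by \eqref{decay}. The third term then tends to $0$ by Cauchy--Schwarz.

\begin{lemma}\label{kernel}
Let $G_\infty$ be infinite and transitive with $p_c<1$, and let $\eps>0$. There is a finite positive combination $\mu$ of indicator functions of balls of radius at least $1$ such that, at $p_c$,
\[
\cL(\mu)=1,\qquad\cQ(\mu,\mu)<1+\eps,\qquad\sum_s\mu(s)\tau_s^2<\eps.
\]
\end{lemma}

\begin{proof}
Since $\tau_t\to0$ as $t\to\infty$, there is a ball of radius $r$ on which the sum of $\tau_t$ is maximal. Let $\nu_r$ be its indicator function divided by this sum. By transitivity and maximality, $\nu_r$ is normalised. Since $\chi(p_c)=\infty$, we have $\sup\nu_r\to0$ as $r\to\infty$, and therefore $\sum_s\nu_r(s)\tau_s^2\to0$.

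Take $J>52/\eps$. By \eqref{orth}, we can successively choose radii $r_1<\dots<r_J$ such that $\sum_s\nu_{r_j}(s)\tau_s^2<\eps$ and $\cQ(\nu_{r_i},\nu_{r_j})<1+\eps/2$ for $i<j$. By \eqref{26}, the average $\mu$ of the $\nu_{r_j}$ satisfies $\cQ(\mu,\mu)\le26/J+1+\eps/2$.
\end{proof}

Far enough in a critical sequence with limit $G_\infty$, this function satisfies
\begin{equation}\label{almost}
\cL(\mu)=1+o(1)\qquad\text{and}\qquad1-2\cL(\mu)+\cQ(\mu,\mu)\le\eps.
\end{equation}

\begin{proposition}\label{mixing}
Let $G_\infty$ be infinite and transitive with $p_c<1$. The limit \eqref{iic} exists. Along every critical sequence with limit $G_\infty$, and for every local function $\phi$,
\[
\frac1\chi\sum_a\EE\big[(\phi_a-\IIC[\phi])(\phi_o-\IIC[\phi])\,;\,a\lr o\big]\longrightarrow0.
\]
\end{proposition}

\begin{proof}
Let $\phi,\phi'$ be local functions of radii at most $k$. Take $\mu$ from Lemma \ref{kernel} with $\eps<1$, and put $m=\sum_s\mu(s)\EE[\phi_o\,;\,s\lr o]$, computed on $G_\infty$ at $p_c$. We show that, along any critical sequence,
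\begin{equation}\label{mix}
\limsup\Big|\frac1\chi\sum_a\EE[\phi'_a(\phi_o-m)\,;\,a\lr o]\Big|\le C\sqrt\eps,
\end{equation}
where $C$ depends only on $k$ and $G_\infty$.

Let $T$ be the union of $\Lambda_k(o)$ and the support of $\mu$, and let $\rho>0$. Choose $r$ so that, eventually, $T$ is connected to distance $r-k-1$ from $o$ with probability at most $\rho$. The vertices $a\in\Lambda_r(o)$ contribute $O(1)=o(\chi)$ to all the sums below. For any other $a$, condition on the states $\eta$ of the edges of $\Lambda_k(a)$. This determines $\phi'_a$, and it changes connection probabilities within $T$, with or without the factor $\phi_o$, by $O(\rho)$. We apply Lemma \ref{localpic} to the conditioned model, with $b=o$, $\nu=\mu$ and the function $(\phi-m)/2$.

Each of $\tau(a,o)$, $\cE(a,o)$ and the second error term is linear in the connection probabilities which involve $a$, and averaging over $\eta$ restores the unconditioned values of these. By \eqref{cap} and \eqref{almost}, the averages of $\cE(a,o)$ thus sum to at most $(\eps+O_\mu(\rho)+o(1))\chi$. By Cauchy--Schwarz, the first error terms sum to at most $(\eps+O_\mu(\rho)+o(1))^{1/2}\chi$. Since $\tau(v,s)\le p^{-k}\tau_s$ for $v\in\Lambda_k(o)$, the second error terms sum to at most $(C\eps+O_\mu(\rho))\chi$.

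After multiplication by $\phi'_a$, and up to an error $(O_\mu(\rho)+o(1))\chi$, the main terms sum to
\[
\frac12\sum_s\mu(s)\,\EE[\phi_o-m\,;\,s\lr o]\sum_a\EE[\phi'_a\,;\,a\lr s].
\]
The inner sum does not depend on $s$, and is at most $\chi$ in absolute value. The remaining sum over $s$ tends to $0$, by the choice of $m$. Letting $\rho\to0$ proves \eqref{mix}.

Now take $\phi'=1$ and the constant sequence of graphs $G_\infty$, with $p\uparrow p_c$. All limit points in \eqref{iic} lie within $C\sqrt\eps$ of $m$. So the limit exists, and $m\to\IIC[\phi]$ as $\eps\to0$. It remains to apply \eqref{mix} with $\phi'=(\phi-\IIC[\phi])/2$.
\end{proof}

\subsection{Admissible graphs have no small, almost invariant approximate subgroups}

This is the only place where (a) or (b) is used. In case (b) we lift sets of vertices to the automorphism group, as in \cite{tt21}. We write $\|\cdot\|_2$ for the norm in $\ell^2$.

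\begin{lemma}\label{geometry}
Consider a sequence of graphs in an admissible family. Suppose that each carries a function $F(s,t)$ and two relations $t\in B(s)$ and $t\in B'(s)$, all three symmetric and automorphism-invariant, with $\one_{B(s)}\le F(s,\cdot)\le\one_{B'(s)}$. Let $N=|B(o)|\ge1$. The following three conditions cannot all hold.
\begin{enumerate}
\item[(1)] $N=o(n)$ and $|B'(o)|=O(N)$.
\item[(2)] For a fixed $c>0$, at least $cN^2$ pairs $s,t\in B(o)$ satisfy $t\in B'(s)$.
\item[(3)] $\max_{y\sim o}\|F(o,\cdot)-F(y,\cdot)\|_2^2=o(N)$.
\end{enumerate}
Moreover, every infinite local limit of graphs in the family has $p_c<1$.
\end{lemma}

\begin{proof}
Suppose that the three conditions hold. In case (a), transitivity and the symmetry of $F$ give
\[
\sum_{t\sim t'}\big(F(o,t)-F(o,t')\big)^2=\frac1n\sum_{t\sim t'}\|F(t,\cdot)-F(t',\cdot)\|_2^2=o(N).
\]
The function $F(o,\cdot)$ is eventually supported on at most half of the vertices. By Cheeger's inequality, the left-hand side is at least $h^2N/(2\Delta)$, a contradiction.

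In case (b), let $X=\{g\in\Gamma:go\in B(o)\}$, and define $X'$ likewise from $B'$. Then $X=X^{-1}$, $|X'|=O(|X|)$ and $|X|=o(|\Gamma|)$. At least $c|X|^2$ pairs $g_1,g_2\in X$ satisfy $g_1^{-1}g_2\in X'$. By Cauchy--Schwarz, the equation $x_1x_2=x_3x_4$ has at least $c^2|X|^4/|X'|$ solutions in $X$. So (E6) provides $H\lhd L$, and a coset $xL$ with $|X\cap xL|\ge|X|/C$.

We show that $L$ has bounded index. Let $\varphi(g)=F(o,go)$. The symmetric set $S=\{\gamma\in\Gamma:\gamma o\in\Lambda_1(o)\}$ generates $\Gamma$. By (3), left translation by an element of $S$ moves $\varphi$ by $o(|X|^{1/2})$ in $\ell^2(\Gamma)$. Fix $k$, and suppose that $L$ has index at least $k$. Then there are $k$ distinct cosets $\gamma xL$ with $\gamma\in S^k$. The sum of $\varphi^2$ over each of them is at least $(1/C-o(1))|X|$. As $\|\varphi\|_2^2\le|X'|=O(|X|)$, this bounds $k$.

Since $|H|\le C|X|=o(|\Gamma|)$, it follows that $|L/H|\to\infty$. The order of a finite nilpotent group is bounded in terms of its step and of the order of its abelianisation. Hence $|L/[L,L]|\to\infty$, which contradicts (b).

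Finally, suppose that an infinite local limit has $p_c=1$. By (E3), its balls satisfy $r\le|\Lambda_r|\le Cr$. Let $r\to\infty$ so slowly that the balls of radius $r^2$ agree with those of the limit. Then $B=\Lambda_r$, $B'=\Lambda_{2r}$ and $F(s,t)=\min\{1,(2-\operatorname{dist}(s,t)/r)_+\}$ satisfy (1), (2) and (3), which is impossible.
\end{proof}

\subsection{Level sets and proof of Theorem \ref{triangle}}

On a finite transitive graph, for $\ell>0$ and $X\ge\chi$, define
\[
B_\ell(s)=\{t:\tau(s,t)\ge\ell\},\qquad\chi_\ell=\sum_{t\in B_\ell(o)}\tau_t,\qquad\Psi(\ell)=\ell^{-1/4}+X\Big(\frac X{n\ell}\Big)^8,
\]
and let $R=\max_{0<\ell\le1}\chi_\ell/\Psi(\ell)$. The maximum is attained at one of the values of $\tau$. We have $\sum_t\tau_t^{3/2}=\frac12\int_0^1\chi_\ell\,\ell^{-1/2}d\ell$. Bound $\chi_\ell$ by $X$ for $\ell\le X/n$, and by $R\Psi(\ell)$ otherwise. With \eqref{young}, this gives
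\begin{equation}\label{nablaR}
\nabla\le C(1+R)^2(1+X^3/n).
\end{equation}

\begin{proposition}\label{core}
Along a critical sequence of graphs in an admissible family, $R$ is bounded, for any choice of $X\ge\chi$.
\end{proposition}

\begin{proof}
Suppose that $R\to\infty$ along a subsequence, and let $\ell_0$ attain the maximum. We check the conditions of Lemma \ref{geometry} for
\[
B=B_{\ell_0},\qquad B'=B_{\ell_0/100},\qquad F=\min\{1,(2\tau/\ell_0-1)_+\}.
\]
Write $\chi_0=\chi_{\ell_0}$, and note that $\chi_0\ge R\to\infty$. For each $\ell\le1$, the function $\nu_\ell=\one_{B_\ell(o)}/\chi_\ell$ is normalised, because $\chi_\ell$ is the sum of the $|B_\ell(o)|$ largest values of $\tau(s,\cdot)$.

\emph{Condition (1).} By the maximality of $\ell_0$, for every $u\ge1$,
\begin{equation}\label{regular}
\chi_{u\ell_0}\le u^{-1/4}\chi_0,\qquad\chi_{\ell_0/u}\le u^8\chi_0.
\end{equation}
Taking $u=16$ in the first inequality gives $\ell_0N\le\chi_0\le32\,\ell_0N$. The second one then gives $|B'(o)|\le100\chi_{\ell_0/100}/\ell_0=O(N)$. Moreover, $\chi_0\le X$ and $\ell_0\le X/N$, so $R\le(n\ell_0/X)^8\le(n/N)^8$. Hence $N=o(n)$.

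\emph{Condition (2).} Applying \eqref{cap} to multiples of $\nu_{\ell_0}$ shows that $\cQ(\nu_{\ell_0},\nu_{\ell_0})\ge1$. By \eqref{26},
\[
\sum_{s,t\in B(o)}\tau_s\,\tau(s,t)\ge\chi_0^2/26.
\]
Let $u=200^4$. By \eqref{regular}, the terms with $\tau_s\ge u\ell_0$ sum to at most $\chi_0^2/200$, and so do the terms with $\tau(s,t)\ge u\ell_0$. The terms with $\tau(s,t)<\ell_0/100$ sum to at most $\chi_0N\ell_0/100\le\chi_0^2/100$. The remaining terms thus sum to at least $\chi_0^2/60$, and each is at most $u^2\ell_0^2$. So there are at least $N^2/(60u^2)$ of them.

\emph{Condition (3).} Let $\eps>0$ and take $\mu$ from Lemma \ref{kernel}. For $\ell\le\ell_0$, apply \eqref{cap} to $\mu+\sqrt\eps\,\nu_\ell$. By \eqref{26} and \eqref{almost},
\[
0\le\eps-2\sqrt\eps+2\sqrt\eps\,\cQ(\mu,\nu_\ell)+26\eps,
\]
so that $\cQ(\mu,\nu_\ell)\ge1-14\sqrt\eps$. Since $\sup\nu_\ell\le1/\chi_0\to0$, we can use \eqref{orth}. It shows that eventually, for all $\ell\le\ell_0$,
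\begin{equation}\label{flux}
\sum_s\mu(s)\tau_s\,\delta_\ell(s)\le15\sqrt\eps\,\chi_\ell,\qquad\text{where }\delta_\ell(s)=\chi_\ell-\sum_{t\in B_\ell(o)}\tau(s,t).
\end{equation}

The sets $B_\ell(o)$ and $B_\ell(s)$ have the same size, and $\tau(s,\cdot)$ sums to $\chi_\ell$ on the latter. Therefore
\[
\delta_\ell(s)=\sum_{t\in B_\ell(o)\triangle B_\ell(s)}|\tau(s,t)-\ell|.
\]
A vertex $t$ belongs to this symmetric difference whenever $\ell$ lies strictly between $\tau(o,t)$ and $\tau(s,t)$. Setting $\operatorname{d}(x,y)=\|F(x,\cdot)-F(y,\cdot)\|_2$, we deduce that
\[
\int_{\ell_0/2}^{\ell_0}\delta_\ell(s)\,d\ell\ge\frac{\ell_0^2}8\operatorname{d}(o,s)^2.
\]
Integrating \eqref{flux} and using \eqref{regular}, we obtain
\begin{equation}\label{avg}
\sum_s\mu(s)\tau_s\operatorname{d}(o,s)^2\le60\sqrt\eps\,\chi_{\ell_0/2}/\ell_0\le C\sqrt\eps\,N.
\end{equation}

Let $d_*=\max_{y\sim o}\operatorname{d}(o,y)$ and $S=\{x:\operatorname{d}(o,x)\ge d_*/2\}$. By transitivity, every vertex $s$ has a neighbour $s'$ with $\operatorname{d}(s,s')=d_*$, and then $s$ or $s'$ belongs to $S$. Hence, in any ball of radius at least $1$, each vertex $t$ is within distance $2$ of a vertex $x\in S$ of that ball, and $\tau_t\le p^{-2}\tau_x$. As $\mu$ is a positive combination of indicators of such balls,
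\[
\sum_{x\in S}\mu(x)\tau_x\ge\frac{p^2}{1+\Delta^2}\,\cL(\mu).
\]
With \eqref{avg}, this gives $d_*^2\le C'\sqrt\eps\,N$ eventually, where $C'$ does not depend on $\eps$. So (3) holds, and Lemma \ref{geometry} is contradicted.
\end{proof}

\begin{lemma}\label{locality}
Suppose that finite transitive graphs converge locally to an infinite graph with critical parameter $p_c<1$. If $q<p_c$, then $\chi(q)$ stays bounded. If $p_c<q<1$, then $\nabla(q)\to\infty$.
\end{lemma}

\begin{proof}
The first claim is contained in (E3), which also implies that $\chi(p_c)\to\infty$. If $\nabla(q)$ were bounded along a subsequence, then \eqref{diff} would eventually give $\chi'\ge c\chi^2$ on $[p_c,q]$. It would follow that $\chi(p_c)\le1/(c(q-p_c))$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triangle}]
Suppose that there is a sequence of graphs and parameters with $\chi(p)\le An^{1/3}$ and $\nabla(p)\to\infty$. Then $n\to\infty$, and we may assume that the graphs converge locally. The limit has $p_c<1$ by Lemma \ref{geometry}. By Lemma \ref{locality} and a diagonal argument, we may decrease the parameters so that $\limsup p\le p_c$, while still $\nabla(p)\to\infty$. Since $\nabla\le\chi^2$, the same lemma then gives $p\to p_c$. We thus have a critical sequence. Proposition \ref{core} with $X=An^{1/3}$ and \eqref{nablaR} show that $\nabla(p)$ is bounded, a contradiction.
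\end{proof}

\subsection{Proof of Theorem \ref{main}}

By compactness, it suffices to treat a sequence of graphs which converges locally to some $G_\infty$. Constants may depend on this sequence. Lemmas \ref{geometry} and \ref{locality} and Theorem \ref{triangle} show that $p_*\to p_c(G_\infty)\in(0,1)$. By Theorem \ref{triangle} and \eqref{diff}, $\chi'$ is of order $\chi^2$ on $[0,p_*]$ wherever $\chi$ exceeds a constant. Integrating,
\begin{equation}\label{sub}
\frac c{n^{-1/3}+p_*-p}\le\chi(p)\le\frac C{n^{-1/3}+p_*-p}\qquad\text{for }p\le p_*.
\end{equation}

\begin{proof}[Proof of (i) and (ii)]
Counting the vertices that lie in large clusters gives
\begin{equation}\label{count}
\PP(|\Cmax|\ge m)\le\frac nm\,\PP(|C_o|\ge m)\le\frac{n\chi}{m^2}.
\end{equation}
Together with \eqref{sub}, this proves (i).

Now let $1\le u\le\log n$ and $p\le p_*+un^{-1/3}$. Apply \eqref{entropy} with $p_2=p_*+un^{-1/3}$ and $p_1=p_*-m^{-1/2}-un^{-1/3}$. By \eqref{sub},
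\begin{equation}\label{tail}
\PP_p(|C_o|\ge m)\le C(m^{-1/2}+un^{-1/3}),
\end{equation}
the bound being trivial when $p_1<p_*/2$. With $M$ as in (E5), it follows that
\begin{equation}\label{chiM}
\chi(p)\le C\sum_{m\le M}\PP_p(|C_o|\ge m)\le C(\sqrt M+un^{-1/3}M).
\end{equation}
Suppose that $\lambda$ is bounded. By \eqref{count} and \eqref{tail}, $|\Cmax|/n^{2/3}$ is tight and $M=O(n^{2/3})$. By \eqref{sub} we have $\chi\ge cn^{1/3}$, so \eqref{chiM} gives $M\ge cn^{2/3}$. Then (E5) shows that $n^{2/3}/|\Cmax|$ is tight.
\end{proof}

\begin{proof}[Proof of (iv)]
The graphs and parameters form a critical sequence, and $\chi=O(n^{1/3})$ by \eqref{chiM}. Summing over all clusters $K$ and using Proposition \ref{mixing},
\[
\EE\sum_K\Big(\sum_{x\in K}(\phi_x-\IIC[\phi])\Big)^2=o(n\chi)=o(n^{4/3}).
\]
Keep only the term $K=\Cmax$, and use (ii).
\end{proof}

\begin{proof}[Proof of (iii)]
If (iii) fails, then by (E5) we have $M=O(n^{2/3})$ along a subsequence. As $M$ is non-decreasing in $p$, we may assume that $\lambda\le\log n$. For $1\le u\le\lambda$, consider the parameter $p_*+un^{-1/3}$, and put $\kappa(u)=\chi/n^{1/3}\ge1$. By \eqref{chiM}, $\kappa(u)\le Cu$. We will find constants $\kappa_0$ and $c>0$ such that
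\begin{equation}\label{ode}
\kappa'(u)\ge c\sqrt{\kappa(u)}\qquad\text{whenever }\kappa(u)\ge\kappa_0.
\end{equation}
By Theorem \ref{triangle} and \eqref{diff}, $\kappa$ reaches $\kappa_0$ at a bounded value of $u$. So \eqref{ode} forces $\kappa$ to grow quadratically, which is a contradiction since $\lambda\to\infty$.

Every choice of $u$ along the sequence gives a critical sequence. Proposition \ref{core} with $X=\chi$ therefore gives, uniformly in $u$,
\begin{equation}\label{profile}
\chi_\ell\le C\Big(\ell^{-1/4}+\chi\Big(\frac\chi{n\ell}\Big)^8\Big),\qquad\nabla\le C\kappa^3=o(\chi).
\end{equation}
By (E5), there is a constant $\alpha$ such that $\EE[|C_o|\,;\,|C_o|\le\alpha M]\ge\chi/2$. Apply Lemma \ref{fresh} with $a=o$ and $\psi(K)=|K|\one\{|K|\le\alpha M\}$, and sum over $s$. The tree-graph bound gives $\sum_s\tau_s\EE[|C_s|\,;\,o\in C_s]\le\chi\nabla$, so
\begin{equation}\label{lower}
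\EE\sum_j\psi(K_j)\sum_{s\in K_j}\tau(v_j,s)\ge\tfrac12\chi^2-\chi\nabla.
\end{equation}

Let $\ell_1=\kappa^{1/2}\chi/n=\kappa^{3/2}n^{-2/3}$, and let $\ell_2$ be a small constant. We split the left-hand side of \eqref{lower} according to the value of $\tau(v_j,s)$. By Russo's formula, $\EE\sum_j|K_j|=p\chi'$. So the values below $\ell_1$ and the values at least $\ell_2$ together contribute at most $(\ell_1\alpha M+\chi_{\ell_2})\chi'$.

For the intermediate values, note that a given oriented edge $(y,v)$ is a bridge with $s$ and $x$ beyond it with probability at most $\tau_y\,\tau(v,s,x)$. By the tree-graph bound, these values contribute at most $\Delta\chi^2\Theta$, where
\[
\Theta=\sum_{s,z}\tau_{\mathrm{mid}}(o,s)\tau(s,z)\tau(z,o),\qquad\tau_{\mathrm{mid}}=\tau\one\{\ell_1\le\tau<\ell_2\}.
\]
Let $\bar\tau=\tau\one\{\tau\ge\ell_1\}$. Separating the terms in which one of the last two factors is below $\ell_1$, and using \eqref{young},
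\[
\Theta\le\|\tau_{\mathrm{mid}}\|\,\|\bar\tau\|^2+2\ell_1\chi\,\chi_{\ell_1}.
\]
Now $\|\tau_{\mathrm{mid}}\|^{3/2}\le\ell_1^{1/2}\chi_{\ell_1}+\frac12\int_{\ell_1}^{\ell_2}\chi_\ell\,\ell^{-1/2}d\ell$, and similarly for $\bar\tau$. Hence \eqref{profile} gives
\[
\|\tau_{\mathrm{mid}}\|^{3/2}\le C(\ell_2^{1/4}+\kappa^{-9/4}),\qquad\|\bar\tau\|\le C,\qquad\ell_1\chi\,\chi_{\ell_1}\le C(\kappa^{17/8}n^{-1/6}+\kappa^{-1/2}).
\]
Recall that $\kappa\le C\log n$. We can thus fix $\ell_2$ and $\kappa_0$ so that $\Delta\Theta\le1/8$ whenever $\kappa\ge\kappa_0$ and $n$ is large. Then $\chi_{\ell_2}=O(1)$ and $\ell_1M=O(\kappa^{3/2})$, and \eqref{lower} yields $\chi'\ge c\chi^2\kappa^{-3/2}$. Since $\kappa'=n^{-2/3}\chi'$, this is \eqref{ode}.
\end{proof}

\end{document}
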